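\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\pt}{\widehat{\otimes}_\pi}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[GROTHENDIECK SPACES WITH GROTHENDIECK DUALS]{A NONREFLEXIVE
GROTHENDIECK SPACE ALL OF WHOSE DUALS ARE GROTHENDIECK SPACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(\mu_n)_n$ be a bounded sequence of measures on an extremally
disconnected compact space, and let $(e_n)_n$ be the unit vector basis of
$c_0$. We give a dichotomy with constants: suitable convex combinations
$\nu_n$ of the $\mu_n$ either stay close to a single measure, or the tensors
$\nu_n\otimes e_n$ are bounded away from zero by a single operator into
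$\ell^1$. Using it at two interlaced sequences of scales, we construct a
nonreflexive Banach space $X$ such that $X,X^*,X^{**},\dots$ are all
Grothendieck spaces. Thus a Grothendieck space with a Grothendieck dual need
not be reflexive, and a dual Grothendieck space need not have
Pe\l czy\'nski's property (V). We also determine all subspaces and all
quotients of Grothendieck spaces with Grothendieck duals.
\end{abstract}

\maketitle

\section{INTRODUCTION}

For a real Banach space $X$ we write $B_X$ for the closed unit ball and
$X^{(k)}$ for the $k$-th dual, with $X^{(0)}=X$. The projective tensor product
is denoted by $\pt$, and the unit vector basis of $c_0$ by $(e_n)_n$. The space
$X$ is a \emph{Grothendieck space} if every weak$^*$ null sequence in $X^*$ is
weakly null.

The classical nonreflexive examples are $\ell^\infty$ (Grothendieck
\cite{Gr}), $H^\infty$ (Bourgain \cite{Bo}) and the infinite dimensional von
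Neumann algebras (Pfitzner \cite{Pf}). Each contains $c_0$, so its dual has
$\ell^1$ as a quotient and is not a Grothendieck space. This leads to the
following problem.
\begin{quote}
\emph{If $X$ and $X^*$ are both Grothendieck spaces, must $X$ be reflexive?}
\end{quote}
It belongs to the circle of questions opened by Diestel in 1973 \cite{Di} and
surveyed by Gonz\'alez and Kania \cite{GK}. Beanland, Kania and Laustsen
\cite[Section 3]{BKL} meet it in their study of algebras of operators, and
record that no nonreflexive example is known. In such an example, $X$, $X^*$
and $X^{**}$ would all be weakly sequentially complete. Bourgain and Delbaen
\cite{BD} found a nonreflexive space which is weakly sequentially complete
together with its dual, but it is not a Grothendieck space and its bidual
contains $\ell^\infty$. Haydon \cite{Ha} found a nonreflexive Grothendieck
space without copies of $\ell^\infty$, but it is a $C(K)$ space and contains
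$c_0$.

We answer the problem in the negative. Our main result is that \emph{every
Banach space $E$ is a subspace of a space $X$ such that $X^{(k)}$ is a
Grothendieck space for all even $k\geq0$, and $(X/E)^{(k)}$ is a Grothendieck
space for all $k\geq 0$} (Theorem \ref{main}). For $E=\ell^1$ this gives a
nonreflexive Grothendieck space all of whose duals are Grothendieck spaces.

Our Theorem \ref{dich} resembles a result of Randrianantoanina \cite{R}. To obtain a
complemented form of Talagrand's dichotomy \cite{T}, he replaces a sequence
$(x_n)_n$ by the tensors $x_n\otimes e_n$ in $X\pt c_0$, takes convex
combinations in the first factor only, and tests the result against one
operator into $\ell^1$. Our dichotomy is only for scalar measures, where
the transfinite derivation and the measurable selection of \cite{R} are
unnecessary, but it comes with constants. The constants yield an inequality
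that tolerates small errors. It applies to $\ell^\infty(\Delta)$, and also to
the dual of every renorming of $\ell^1(\Gamma)$. We build a space that is
compared with spaces of the first kind along one sequence of scales, and with
renormings of $\ell^1(\Gamma)$ along a second, interlaced sequence.

Section 2 contains the dichotomy and the inequality. The proofs there are
classical gliding hump arguments, and the inequality is a variant of the
quantitative Grothendieck theorems of Bendov\'a \cite{Be} and Lechner
\cite{Le}. The new part is the construction in Section 3. Building a space by
repeated isometric enlargement goes back to Pisier \cite{Ps} and to Bourgain
and Pisier \cite{BP}. We glue the enlargements into an approximation space
\cite{Pi}, whose $\ell^2$-sum plays the same role as in the factorization of
Davis, Figiel, Johnson and Pe\l czy\'nski \cite{DFJP}. Section 3 also gives
the consequences for the properties (V) and (V$^*$), and describes the
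subspaces and quotients of Grothendieck spaces with Grothendieck duals.

For unexplained terms we refer to \cite{AK} and \cite{DU}.

\section{QUANTITATIVE VERSION OF THE COMPLEMENTED DICHOTOMY}

We use the following notation for bounded sequences.
\begin{itemize}
\item[(i)] As in \cite{R} and \cite{T}, we write $(y_n)\ll(x_n)$ for passage
to convex combinations. Here it means that
$y_n\in\conv(x_n,x_{n+1},\dots)$ for every $n$. Subsequences are a special
case.
\item[(ii)] We put $\rho(x_n)=\dist\big(0,\conv(x_1,x_2,\dots)\big)$.
\item[(iii)] For a sequence $(f_n)_n$ of functionals on $X$, we put
$$\sigma(f_n)=\sup_{x\in B_X}\limsup_{n\to\infty}|f_n(x)|.$$
Note that $(g_n)\ll(f_n)$ implies $\sigma(g_n)\leq\sigma(f_n)$.
\end{itemize}

The next proposition is well known. It reduces the Grothendieck property to a
comparison of $\rho$ with $\sigma$.

\begin{prop}\label{basic}
\leavevmode
\begin{itemize}
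\item[(i)] A bounded sequence is weakly null if and only if $\rho$ vanishes on
each of its subsequences. Hence $X$ is a Grothendieck space if and only if
$\rho(f_n)=0$ for every weak$^*$ null sequence $(f_n)_n$ in $X^*$.
\item[(ii)] A bounded sequence in an $\ell^2$-sum of Banach spaces is weakly
null if and only if it is weakly null in each coordinate.
\item[(iii)] Quotients and $\ell^2$-sums of Grothendieck spaces are
Grothendieck spaces. If a closed subspace $E$ of $X$ and the quotient $X/E$
are Grothendieck spaces, then so is $X$.
\end{itemize}
\end{prop}

\begin{proof}
One direction of (i) is Mazur's theorem. For the other, a sequence that is not
weakly null has a subsequence on which some functional is at least $1$.
Statement (ii) holds because finitely supported elements are dense in the dual
of an $\ell^2$-sum.

In (iii), the assertion on quotients is immediate, and the one on sums follows
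from (ii). Suppose that $E$ and $X/E$ are Grothendieck spaces, and let
$(f_n)_n$ be weak$^*$ null in $X^*$. There is $(g_n)\ll(f_n)$ with
$\|g_n|_E\|\to0$, so there are $h_n\in E^\perp=(X/E)^*$ with
$\|g_n-h_n\|\to0$. The sequence $(h_n)_n$ is weak$^*$ null, hence weakly null.
Thus $(g_n)_n$ is weakly null and $\rho(f_n)=0$.
\end{proof}

Throughout, $K$ is an extremally disconnected compact Hausdorff space, that
is, one in which the closure of every open set is open. In such a space the
clopen sets form a base, and disjoint open sets have disjoint closures.
Moreover, a bounded continuous function on an open subset extends continuously
to $K$ with the same bound \cite[1H]{GJ}. For even $k$, the space
$\ell^\infty(\Delta)^{(k)}$ is the dual of an abstract $L$-space, and is
therefore isometric to $C(K)$ for some such $K$.

Recall that the dual of $X\pt c_0$ is the space of operators
$T:X\to\ell^1$, with $\langle T,x\otimes e_n\rangle=\langle Tx,e_n\rangle$.
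The following statement is modelled on \cite[Theorem 1]{R}.

\begin{thm}\label{dich}
Let $(\mu_n)_n$ be a bounded sequence in $C(K)^*$ and let $r>0$. There is
$(\nu_n)\ll(\mu_n)$ for which one of the following holds:
\begin{itemize}
\item[(a)] $\limsup_n\|\nu_n-\nu\|\leq r$ for some $\nu\in C(K)^*$;
\item[(b)] there are pairwise disjoint clopen sets $V_n$, and functions
$h_n\in B_{C(K)}$ vanishing off $V_n$, such that the contraction
$T:C(K)^*\to\ell^1$ given by $T\mu=(\mu(h_n))_n$ satisfies
$\langle T,\nu_n\otimes e_n\rangle\geq r$ for every $n$.
\end{itemize}
\end{thm}

In case (b), changing the signs of the $h_n$ gives
$\|\sum a_n\nu_n\otimes e_n\|\geq r\sum|a_n|$. So $(\nu_n\otimes e_n)_n$ is
then equivalent to the $\ell^1$ basis in $C(K)^*\pt c_0$.

\begin{proof}
Regard the $\mu_n$ as elements of $L^1(\lambda)$, where
$\lambda=\sum 2^{-n}|\mu_n|$. We use the subsequence splitting lemma of Kadec
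and Pe\l czy\'nski \cite[Section 5.2]{AK}: after passing to a subsequence,
there are pairwise disjoint Borel sets $A_n$ such that the sequence
$\alpha_n=\chi_{K\setminus A_n}\mu_n$ is uniformly integrable. Passing to a
further subsequence, we may assume that $(\alpha_n)_n$ converges weakly to
some $\nu$, and that $\|\mu_n-\alpha_n\|=|\mu_n|(A_n)$ converges to some $b$.

\smallskip\noindent
Case 1: $b\leq r$.

By Mazur's theorem, some $(\alpha_n')\ll(\alpha_n)$ converges to $\nu$ in
norm. The same convex combinations of the $\mu_n$ satisfy (a).

\smallskip\noindent
Case 2: $b>r$.

Put $\varepsilon=(b-r)/2$. After discarding finitely many terms, choose
compact sets $C_n\subset A_n$ with $|\mu_n|(C_n)>b-\varepsilon$. Let $\tau$ be
a weak$^*$ cluster point of $(|\mu_n|)_n$. The $C_n$ are disjoint, so
$\tau(C_n)\to0$. By regularity there are clopen sets $U_n\supset C_n$ with
$\tau(U_n)\to0$.

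We choose $n_1<n_2<\cdots$ so that, with $D_j=\bigcup_{i<j}U_{n_i}$,
$$\tau(U_{n_j})<2^{-j}\varepsilon\qquad\text{and}\qquad
|\mu_{n_j}|(D_j)<\varepsilon .$$
At step $j$, the first condition holds for all large indices. The second holds
for infinitely many, because $D_j$ is clopen and $\tau(D_j)<\varepsilon$.

Let $\nu_j=\mu_{n_j}$ and $V_j=U_{n_j}\setminus D_j$. The $V_j$ are disjoint
and clopen, and $|\nu_j|(V_j)>b-2\varepsilon=r$. Hence there is
$h_j\in B_{C(K)}$ vanishing off $V_j$ with $\nu_j(h_j)\geq r$. This is (b).
\end{proof}

We say that $F$ is $d$-isomorphic to $G$ if there is an isomorphism $U$ of $G$
onto $F$ with $\|U\|\leq1$ and $\|U^{-1}\|\leq d$.

\begin{prop}\label{ineq}
If $F$ is $d$-isomorphic to $C(K)$, then every bounded sequence $(f_n)_n$ in
$F^*$ satisfies
$$\rho(f_n)\leq 3d\,\sigma(f_n).$$
\end{prop}

\begin{proof}
Take $U:C(K)\to F$ as above and put $\mu_n=U^*f_n$. Then
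$\sigma(\mu_n)\leq\sigma(f_n)$ and $\rho(f_n)\leq d\rho(\mu_n)$. So it
suffices to show that $\rho(\mu_n)\leq3r$ whenever $r>\sigma(\mu_n)$. Let
$(\nu_n)_n$ be given by Theorem \ref{dich} for this $r$. Then
$\sigma(\nu_n)<r$.

Suppose that (b) holds. For $A\subset\N$, let $V_A$ be the closure of
$\bigcup_{n\in A}V_n$. It is clopen, and disjoint sets $A$ give disjoint sets
$V_A$. Therefore $m_n(A)=|\nu_n|(V_A)$ defines a uniformly bounded sequence of
nonnegative finitely additive measures on the subsets of $\N$. For such a
sequence and any $\varepsilon>0$, Rosenthal's lemma \cite[Lemma I.4.1]{DU}
gives an infinite set $A$ with
$$m_n(A\setminus\{n\})<\varepsilon\qquad(n\in A).$$
Choose $h\in B_{C(K)}$ equal to $h_n$ on $V_n$ for every $n$, and let
$x=h\chi_{V_A}\in B_{C(K)}$. For $n\in A$,
$$\nu_n(x)\geq\langle T,\nu_n\otimes e_n\rangle-m_n(A\setminus\{n\})
>r-\varepsilon .$$
As $\varepsilon$ is arbitrary, $\sigma(\nu_n)\geq r$, a contradiction.

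Thus (a) holds. For $x\in B_{C(K)}$ we have
$|\nu(x)|\leq\limsup_n|\nu_n(x)|+r\leq2r$. Hence
$\limsup_n\|\nu_n\|\leq3r$, and $\rho(\mu_n)\leq3r$.
\end{proof}

\section{APPLICATIONS: GROTHENDIECK SPACES WITH GROTHENDIECK DUALS}

We first describe what a nonreflexive example must look like. A series
$\sum x_n$ is weakly unconditionally Cauchy (W.U.C.) if
$\sum|x^*(x_n)|<\infty$ for every functional $x^*$. The next two properties
are due to Pe\l czy\'nski \cite{Pe}.

\begin{df}
A space $X$ has property (V) if every operator on $X$ that maps W.U.C. series
to unconditionally convergent series is weakly compact.
\end{df}

\begin{df}
A space $X$ has property (V$^*$) if a bounded set $A\subset X$ is relatively
weakly compact as soon as $\sup_{x\in A}|x_n^*(x)|\to0$ for every W.U.C.
series $\sum x_n^*$ in $X^*$.
\end{df}

\begin{prop}\label{shape}
Let $X$ be nonreflexive, and suppose that $X$ and $X^*$ are Grothendieck
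spaces. Then $X$ is weakly sequentially complete and contains $\ell^1$. It
contains no complemented copy of $\ell^1$, and it has neither property
{\rm (V)} nor property {\rm (V$^*$)}.
\end{prop}

\begin{proof}
In the dual of a Grothendieck space, a weakly Cauchy sequence converges
weak$^*$, hence weakly. So $X^*$, $X^{**}$ and therefore $X$ are weakly
sequentially complete. By Rosenthal's $\ell^1$ theorem, $X$ contains $\ell^1$.

Neither $X$ nor $X^*$ contains $c_0$. In particular, $\ell^1$ is not
complemented in $X$. By the Bessaga--Pe\l czy\'nski theorem, all W.U.C. series
in $X$ and in $X^*$ converge unconditionally. Hence the identity of $X$
violates (V), and $B_X$ violates (V$^*$).
\end{proof}

To treat all duals at once, we use some standard consequences of the
Hahn--Banach theorem. Let $k\geq0$ be even. An operator $S:F\to G$ induces
$S^{(k)}:F^{(k)}\to G^{(k)}$ with the same norm. This operation respects
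compositions. It preserves isometric embeddings, isomorphic embeddings,
surjections and quotient maps, where a quotient map is one that takes the open
unit ball onto the open unit ball. For a closed subspace $F$ of $G$, we regard
$F^{(k)}$ as a subspace of $G^{(k)}$, and then $(G/F)^{(k)}=G^{(k)}/F^{(k)}$
isometrically. Finally, taking $k$-th duals commutes with $\oplus_\infty$ and
with $\ell^2$-sums, together with their coordinate maps.

Here is the main result.

\begin{thm}\label{main}
Every Banach space $E$ is isometric to a subspace of a Banach space $X$ such
that:
\begin{itemize}
\item[(a)] $X^{(k)}$ is a Grothendieck space for every even $k\geq0$;
\item[(b)] $(X/E)^{(k)}$ is a Grothendieck space for every $k\geq0$;
\item[(c)] for odd $k$, the space $X^{(k)}$ is a Grothendieck space if and
only if $E^{(k)}$ is.
\end{itemize}
\end{thm}

The proof needs two lemmas. The first enlarges a given space by a summand
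$\ell^1(\Gamma)$. On the original space, weak$^*$ null sequences of the
enlargement then behave almost as if they came from $\ell^\infty(\Delta)$.

\begin{lem}\label{step}
Let $Z$ be a Banach space and let $0<\delta\leq1$. There are a nonempty set
$\Gamma$ and an equivalent norm on $Z\oplus_1\ell^1(\Gamma)$, extending the
norm of $Z$, such that the renormed space $G$ has the following property. If
$k\geq0$ is even and $(g_i)_i$ is weak$^*$ null in $(G^{(k)})^*$, then
$$\rho\big(g_i|_{Z^{(k)}}\big)\leq4\delta\sup_i\|g_i\| .$$
\end{lem}

\begin{proof}
Embed $Z$ isometrically in a space $I=\ell^\infty(\Delta)$. Let $\Gamma=B_I$
and $F=Z\oplus_1\ell^1(\Gamma)$. The operator
$$q:F\to I,\qquad q(z,a)=z+\sum_{t\in\Gamma}a(t)\,t,$$
is a quotient map. Let $G$ be the vector space $F$ with the norm
$$\|x\|_G=\max\big(\|qx\|_I,\ \delta\|x\|_F\big).$$
Then $\delta\|x\|_F\leq\|x\|_G\leq\|x\|_F$, and both norms restrict to the
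original norm on $Z$.

The map $x\mapsto(qx,\delta x)$ embeds $G$ isometrically in
$I\oplus_\infty F$. It therefore induces an isometric embedding of $G^{(k)}$
in $I^{(k)}\oplus_\infty F^{(k)}$. We identify $G^{(k)}$ and $F^{(k)}$ as
vector spaces, and put $M=\sup_i\|g_i\|$. By the Hahn--Banach theorem there
are $\mu_i\in(I^{(k)})^*$ and $h_i\in(F^{(k)})^*$ with
\begin{equation}\label{split}
g_i=\mu_i\circ q^{(k)}+\delta h_i,\qquad\|\mu_i\|+\|h_i\|\leq M .
\end{equation}

Each $u$ in the open unit ball of $I^{(k)}$ has the form $q^{(k)}x$ with
$x\in B_{F^{(k)}}$. Since $g_i(x)\to0$, \eqref{split} gives
$\limsup_i|\mu_i(u)|\leq\delta M$. Thus $\sigma(\mu_i)\leq\delta M$, and
Proposition \ref{ineq}, applied to $I^{(k)}$, gives
$\rho(\mu_i)\leq3\delta M$.

By \eqref{split} again, for every $\varepsilon>0$ some convex combination of
the $g_i$ is bounded by $4\delta M+\varepsilon$ on $B_{F^{(k)}}$. This ball
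contains $B_{Z^{(k)}}$, which proves the lemma.
\end{proof}

The second lemma is the usual representation theorem for approximation spaces
(see \cite{Pi}). We include the short proof.

\begin{lem}\label{glue}
Let $Y_0\subset Y_1\subset\cdots$ be closed subspaces of a Banach space $Y$,
and put $Y_{-1}=\{0\}$. Let $w_0=1$ and $0<w_{n+1}\leq w_n/2$. For $x\in Y$
put
$$a_n(x)=\frac{\dist(x,Y_{n-1})}{w_n},\qquad
\|x\|_X=\Big(\sum_{n\geq0}a_n(x)^2\Big)^{1/2}.$$
Then $X=\{x\in Y:\|x\|_X<\infty\}$ is a Banach space containing $Y_0$
isometrically. Moreover,
$$Q:\Big(\sum_{n\geq0}Y_n\Big)_{\ell^2}\to X,\qquad
Q\big((y_n)_n\big)=\sum_{n\geq0}w_ny_n,$$
is a surjective operator with $\|Q\|\leq2$.
\end{lem}

\begin{proof}
The map $x\mapsto\big(w_n^{-1}(x+Y_{n-1})\big)_{n\geq0}$ is an isometry of $X$
into $(\sum Y/Y_{n-1})_{\ell^2}$. Its range is closed, because the coordinate
$n=0$ determines each of the others continuously. So $X$ is complete. For
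$x\in Y_0$ we have $\|x\|_X=a_0(x)=\|x\|_Y$.

The series defining $Q$ converges absolutely in $Y$, and its sum $x$ satisfies
$$a_n(x)\leq\sum_{m\geq n}\frac{w_m}{w_n}\|y_m\|
\leq\sum_{j\geq0}2^{-j}\|y_{n+j}\| .$$
The triangle inequality in $\ell^2$ gives $\|Q\|\leq2$.

Now let $x\in X$. For $n\geq-1$, choose $z_n\in Y_n$ with
$\|x-z_n\|_Y\leq2w_{n+1}a_{n+1}(x)$. This is possible even when the right side
is zero, since $Y_n$ is closed. Then $z_{-1}=0$ and $z_n\to x$ in $Y$. The
vectors $y_n=(z_n-z_{n-1})/w_n$ lie in $Y_n$ and satisfy
$\|y_n\|\leq2a_n(x)+a_{n+1}(x)$. Hence $(y_n)_n$ belongs to the $\ell^2$-sum,
and $Q$ maps it to $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We define spaces $Y_n$ and numbers $w_n$, $d_n$ by induction. Start with
$Y_0=E$ and $w_0=d_0=1$. Given $Y_n$, $w_n$ and $d_n\geq1$, put
\begin{equation}\label{scales}
w_{n+1}=\frac{w_n}{2d_n},\qquad\delta_n=w_{n+1}^2 .
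\end{equation}
Let $Y_{n+1}\supset Y_n$ be the space given by Lemma \ref{step} for $Z=Y_n$
and $\delta=\delta_n$. Up to an equivalent norm, $Y_{n+1}$ is the direct sum
of $E$ and finitely many spaces $\ell^1(\Gamma)$. So we can choose
$d_{n+1}\geq1$ such that $Y_{n+1}/E$ is $d_{n+1}$-isomorphic to
$\ell^1(\Gamma_{n+1})$ for some set $\Gamma_{n+1}$.

The purpose of \eqref{scales} is that both
$$\frac{\delta_n}{w_{n+1}}\to0\qquad\text{and}\qquad d_nw_{n+1}\to0 .$$
The first limit will handle the even duals, and the second the odd duals.

All the inclusions $Y_n\subset Y_{n+1}$ are isometric. Let $Y$ be the
completion of $\bigcup_nY_n$, and let $X$ and $Q$ be as in Lemma \ref{glue}.
Then $X$ contains $E$ isometrically. Let $\iota_n:Y_n\to X$ be the inclusion.
The restriction of $Q$ to the $n$-th summand is $w_n\iota_n$, so
$\|\iota_n\|\leq2/w_n$.

\smallskip\noindent
Case 1: Even duals.

Let $k\geq0$ be even, and let $(f_i)_i$ be a weak$^*$ null sequence in the
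unit ball of $(X^{(k)})^*$. Put $f_i^n=f_i\circ\iota_n^{(k)}$. For fixed $n$,
the sequence $(f_i^n)_i$ is weak$^*$ null in $(Y_n^{(k)})^*$ and is bounded by
$2/w_n$. For $m\leq n$, the functional $f_i^m$ is the restriction of $f_i^n$
to $Y_m^{(k)}$.

Apply Lemma \ref{step} to $(f_i^{n+1})_i$. For $m\leq n$ we get
$$\rho\big((f_i^m)_i\big)\leq\rho\big((f_i^n)_i\big)
\leq\frac{8\delta_n}{w_{n+1}}=8w_{n+1}.$$
Letting $n\to\infty$ gives $\rho((f_i^m)_i)=0$. The same argument applies to
every subsequence of $(f_i)_i$. So $(f_i^m)_i$ is weakly null for each $m$.

By Proposition \ref{basic}(ii), the bounded sequence
$$f_i\circ Q^{(k)}=(w_mf_i^m)_{m\geq0}\in
\Big(\sum_{m\geq0}(Y_m^{(k)})^*\Big)_{\ell^2}$$
is weakly null. Since $Q^{(k)}$ is surjective, its adjoint is an isomorphic
embedding. Hence $(f_i)_i$ is weakly null. This proves (a). It also proves (b)
for even $k$, because $(X/E)^{(k)}$ is a quotient of $X^{(k)}$.

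\smallskip\noindent
Case 2: Odd duals.

Put $W=X/E$, $L=Y/E$ and $L_n=Y_n/E$. Let $j:W\to L$ be the contraction
induced by the inclusion of $X$ in $Y$, and let $\pi_n:L\to L/L_n$ be the
quotient map. For $n\geq1$, the number $a_n(x)$ depends only on the class
$x+E$. Therefore
\begin{equation}\label{qnorm}
\|\xi\|_W^2=\|j\xi\|^2+\sum_{n\geq0}w_{n+1}^{-2}\|\pi_nj\xi\|^2
\qquad(\xi\in W).
\end{equation}
In particular, $\|\pi_nj\|\leq w_{n+1}$.

Let $k\geq2$ be even. To show that $W^{(k-1)}$ is a Grothendieck space, take a
weak$^*$ null sequence $(\xi_i)_i$ in the unit ball of $W^{(k)}$. Put
$u_i=j^{(k)}\xi_i$. Since $j^{(k)}$ is an adjoint operator, $(u_i)_i$ is
weak$^*$ null in $L^{(k)}$.

\smallskip\noindent
Claim: $(u_i)_i$ is weakly null.

Fix $n\geq1$. We have
$\dist(u_i,L_n^{(k)})=\|\pi_n^{(k)}u_i\|\leq w_{n+1}$. So there are
$v_i\in L_n^{(k)}$ with
$$\|u_i-v_i\|\leq2w_{n+1}.$$
Regard $(v_i)_i$ as a bounded sequence of functionals on $L_n^{(k-1)}$. Each
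$\varphi$ in the unit ball of $L_n^{(k-1)}$ has a Hahn--Banach extension
$\widetilde\varphi$ in the unit ball of $L^{(k-1)}$, and
$$|v_i(\varphi)|=|v_i(\widetilde\varphi)|
\leq|u_i(\widetilde\varphi)|+2w_{n+1}.$$
Thus $\sigma(v_i)\leq2w_{n+1}$.

The space $L_n^{(k-1)}$ is $d_n$-isomorphic to
$\ell^\infty(\Gamma_n)^{(k-2)}$. Proposition \ref{ineq} therefore gives
$\rho(v_i)\leq6d_nw_{n+1}$, and so
$$\rho(u_i)\leq(6d_n+2)w_{n+1}\leq4w_n .$$
As $n$ is arbitrary, $\rho(u_i)=0$. The same holds for every subsequence,
which proves the claim.

By \eqref{qnorm}, the map
$$R\xi=\big(j\xi,\ w_1^{-1}\pi_0j\xi,\ w_2^{-1}\pi_1j\xi,\ \dots\big)$$
embeds $W$ isometrically in the $\ell^2$-sum of $L,L/L_0,L/L_1,\dots$. Hence
$R^{(k)}$ embeds $W^{(k)}$ isometrically in the $\ell^2$-sum of the $k$-th
duals of these spaces. The coordinates of $R^{(k)}\xi_i$ are $u_i$ and the
vectors $w_{n+1}^{-1}\pi_n^{(k)}u_i$. By the claim, each coordinate tends
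weakly to zero as $i\to\infty$. Proposition \ref{basic}(ii) shows that
$(R^{(k)}\xi_i)_i$, and hence $(\xi_i)_i$, is weakly null. This completes the
proof of (b).

Finally, for odd $k$ the space $X^{(k)}$ contains $(X/E)^{(k)}$ as a subspace,
with quotient $E^{(k)}$. So (c) follows from (b) and Proposition
\ref{basic}(iii).
\end{proof}

We can now settle the problem of the introduction. For the separable version
we use the same reduction as \cite{R}, which is due to Heinrich and Mankiewicz
\cite[Proposition 3.4]{HM}.

\begin{lem}\label{HM}
Every separable subspace of a Banach space $X$ lies in a separable closed
subspace $Z$ for which the restriction map $X^*\to Z^*$ has a linear isometric
right inverse.
\end{lem}

\begin{thm}\label{example}
\leavevmode
\begin{itemize}
\item[(a)] There is a nonreflexive Banach space $X$ such that $X^{(k)}$ is a
Grothendieck space for every $k\geq0$.
\item[(b)] There is a separable nonreflexive Banach space $Z$ such that
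$Z^{(k)}$ is a Grothendieck space for every $k\geq1$. In particular, $Z^*$ is
a nonreflexive dual Grothendieck space which contains no copy of $c_0$ and
fails property {\rm (V)}.
\item[(c)] There is a nonreflexive Grothendieck space which is isomorphic to
its own dual.
\end{itemize}
\end{thm}

\begin{proof}
(a) Apply Theorem \ref{main} to $E=\ell^1$. The odd duals of $\ell^1$ are
Grothendieck spaces by Proposition \ref{ineq}, so every $X^{(k)}$ is a
Grothendieck space. Since $X$ contains $\ell^1$, it is not reflexive.

(b) Apply Lemma \ref{HM} to $\ell^1\subset X$. The space $Z$ is not reflexive,
and $Z^*$ is isomorphic to a complemented subspace of $X^*$. Hence $Z^{(k)}$
is isomorphic to a complemented subspace of $X^{(k)}$ for every $k\geq1$, and
is a Grothendieck space. The last assertion follows from Proposition
\ref{shape}, applied to $Z^*$.

(c) Let $S$ be the $\ell^2$-sum of the spaces $\ell^2(X^{(k)})$ for $k\geq1$.
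It is not reflexive, and it is a Grothendieck space by Proposition
\ref{basic}(iii). Its dual is the same sum taken over $k\geq2$. Write
$X^{(3)}=X^*\oplus N$. Since $\ell^2(X^*)$ is isomorphic to its square,
$$\ell^2(X^{(3)})\cong\ell^2(X^*)\oplus\ell^2(N)
\cong\ell^2(X^*)\oplus\ell^2(X^{(3)}).$$
Hence $S^*\cong\ell^2(X^*)\oplus S^*\cong S$.
\end{proof}

\begin{rem}
A dual space with property (V) is a Grothendieck space (see
\cite[Section 3.1]{GK}). Part (b) shows that the converse fails.
Complexification gives the same examples over the complex scalars.
\end{rem}

Since $E$ is arbitrary in Theorem \ref{main}, we can also identify the
subspaces and quotients of the spaces under study. The obvious necessary
conditions turn out to be sufficient.

\begin{thm}\label{subquot}
Let $E$ be a Banach space.
\begin{itemize}
\item[(a)] $E$ is isomorphic to a subspace of a Grothendieck space with a
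Grothendieck dual if and only if $E^*$ is a Grothendieck space.
\item[(b)] $E$ is isomorphic to a quotient of a Grothendieck space with a
Grothendieck dual if and only if $E$ is a Grothendieck space.
\end{itemize}
\end{thm}

\begin{proof}
Both conditions are necessary, because the Grothendieck property passes to
quotients. Sufficiency in (a) is contained in Theorem \ref{main}.

For (b), let $E$ be a Grothendieck space and write $E=\ell^1(\Gamma)/N$. Let
$X\supset N$ be given by Theorem \ref{main} for the space $N$. Form the
pushout
$$P=\big(X\oplus_1\ell^1(\Gamma)\big)\big/\{(z,-z):z\in N\}.$$
By the triangle inequality, the natural maps of $X$ and of $\ell^1(\Gamma)$
into $P$ are isometric embeddings. The corresponding quotients are
$$P/X\cong\ell^1(\Gamma)/N=E,\qquad P/\ell^1(\Gamma)\cong X/N .$$
By the first of these and Proposition \ref{basic}(iii), $P$ is a Grothendieck
space with quotient $E$. By the second, $P^*$ contains $(X/N)^*$ with quotient
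$\ell^\infty(\Gamma)$. Both are Grothendieck spaces, hence so is $P^*$.
\end{proof}

By \cite{Pf} and \cite{Bo}, part (b) applies to every von Neumann algebra and
to $H^\infty$, and part (a) applies to their preduals.

Two related questions are not decided by our argument. The second is from
\cite{BKL}, where it is observed that a positive answer requires both $X$ and
$X^*$ to be Grothendieck spaces.

\medskip\noindent
{\bf Question 1:} Is there a nonreflexive space $X$ such that all ultrapowers
of $X$ and of $X^*$ are Grothendieck spaces?

\medskip\noindent
{\bf Question 2:} Is there a nonreflexive space $X$ such that the space of all
operators on $X$ is a Grothendieck space?

\end{document}
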